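# Second-class particles and KPZ exponents for every finite-range asymmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the exclusion process on $\mathbb Z$ with an arbitrary finite-range jump law of nonzero mean. We prove that a second-class particle in a rarefaction fan has an almost sure limiting speed, so every such model has a speed process. In equilibrium we prove that, at every large time $t$, the current variance along the characteristic has order $t^{2/3}$ and the diffusivity has order $t^{1/3}$. We also show that filling a half-line has no effect more than $t^{2/3+\varepsilon}$ beyond the characteristic, and that current fluctuations from step initial data are $O(t^{1/3+\varepsilon})$. The proofs use neither integrability nor microscopic concavity.

## 1. Introduction

### The model

Let $p$ be a probability on $\{-R,\dots,R\}\setminus\{0\}$ with drift $\gamma=\sum_z zp(z)\neq0$. We assume that its support generates $\mathbb Z$; otherwise the process splits into independent copies on sublattices.

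Each ordered pair $(x,y)$ carries a Poisson clock of rate $p(y-x)$. At a *ring* $x\to y$, a particle at $x$ moves to $y$ if $y$ is empty. All processes use the same clocks, so the order $\eta\le\zeta$ is preserved. We identify configurations with subsets of $\mathbb Z$. Two processes that differ at one site always differ at exactly one site $X(t)$, the *second-class particle*.

Let $(u_x)$ be i.i.d. uniform on $[0,1]$, and let $\xi^\rho$ start from $\{x:u_x\le\rho\}$. This process is stationary. Its flux and characteristic speed are
$$F(\rho)=\gamma\rho(1-\rho),\qquad a(\rho)=\gamma(1-2\rho).$$
Under $P_\rho$, the particle $X$ starts at $0$ and the other sites are filled as in $\xi^\rho_0$. The diffusivity is $\mathcal D(t)=t^{-1}E_\rho(X(t)-a(\rho)t)^2$.

The current $h^\eta_t(y)$ is the number of particles that go from $(-\infty,0]$ at time $0$ to $(y,\infty)$ at time $t$, minus the number that go from $(0,\infty)$ to $(-\infty,y]$. Adding a particle at $x$ changes it by
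$$\mathbf 1\{X(t)>y\}-\mathbf 1\{x>0\}.\tag{1}$$

For $\gamma>0$ and $1\ge\lambda>\rho\ge0$, a *$(\lambda,\rho)$-fan* is a process started from $\xi_0^\lambda$ on $x<0$ and $\xi_0^\rho$ on $x>0$, with any value at $0$. Step data is the case $(1,0)$.

### Previous results

*Rarefaction fans.* Ferrari and Kipnis [FK] proved for TASEP that $X(t)/t$ converges in law to a uniform variable. Ferrari, Gonçalves and Martin [FGM] extended this to nearest-neighbour ASEP and noted that the argument covers general jump laws; see also [BN]. Rezakhanlou [R] studied the motion along characteristics over bounded macroscopic times.

Almost sure convergence was proved for TASEP in [MG, FP], and led to the speed process of Amir, Angel and Valkó [AAV]. For nearest-neighbour ASEP it was conjectured in [AAV] and proved by Aggarwal, Corwin and Ghosal [ACG] using exact formulas. Drillick and Haunschmid-Sibitz [DH] treated the stochastic six-vertex model, with error $t^{7/9+\varepsilon}$. To my knowledge, almost sure convergence was not known for any $p$ as above with jumps beyond nearest neighbours.

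*Fluctuations.* Balázs and Seppäläinen [BS1, BS2] proved $\mathcal D(t)\asymp t^{1/3}$ and $\operatorname{Var}h_t(a(\rho)t)\asymp t^{2/3}$ for nearest-neighbour jumps. Their method rests on an ordering property called microscopic concavity [BKS]. For general $p$, Quastel and Valkó [QV1, QV2] proved the upper bound $\mathcal D(t)\le Ct^{1/3}$. They obtained the matching lower bound only for a Laplace transform in time.

Quastel and Sarkar [QS] approach the KPZ fixed point by comparison with TASEP. Their non-nearest-neighbour result requires special random initial data and, in the form used by Dauvergne and Zhang [DZ], a regime that perturbs TASEP. We do not use it.

### New results

A quantity is *negligible* if it is $O(T^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Throughout, $\varepsilon>0$ is arbitrarily small.

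**Theorem 1 (speed).** Let $\gamma>0$, and start a second-class particle at the origin of a $(\lambda,\rho)$-fan. There is a random variable $U$, uniform on $[a(\lambda),a(\rho)]$, such that almost surely
$$X(t)=Ut+O(t^{8/9+\varepsilon}).$$

In particular, put label $i$ at each site $i$ and give smaller labels priority. Each label is a second-class particle for step data. So almost surely every label has a speed $U_i$, uniform on $[-\gamma,\gamma]$. This *speed process* is a factor of the clocks, and hence is shift-ergodic.

**Theorem 2 (equilibrium exponents).** Let $\rho\in(0,1)$ and $a=a(\rho)$. There are $c,C>0$ such that, for all large $t$,
$$ct^{2/3}\le \operatorname{Var}h_t^{\xi^\rho}(at)\le Ct^{2/3},\qquad ct^{1/3}\le\mathcal D(t)\le Ct^{1/3}.$$
Moreover $\sup_{t\le T}|X(t)-at|\le T^{2/3+\varepsilon}$ w.o.p. under $P_\rho$. Consequently $E_\rho|X(t)-at|^m=t^{2m/3+o(1)}$ for every $m\ge1$.

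The two displayed upper bounds follow from [QV2]. The lower bounds and the tail bound are new for general $p$.

**Theorem 3 (far from equilibrium).** Let $\gamma>0$ and $\sigma\in(0,1)$. Let $\xi^{\sigma,+}$ start from $\xi_0^\sigma$ with all sites $x\le0$ filled. Let $\xi^{\sigma,-}$ start from $\xi^\sigma_0$ with all sites $x\ge0$ emptied.

(a) W.o.p., for all $t\le T$,
$$\xi_t^{\sigma,+}=\xi_t^\sigma\ \text{ on }(a(\sigma)t+T^{2/3+\varepsilon},\infty),\qquad \xi_t^{\sigma,-}=\xi_t^\sigma\ \text{ on }(-\infty,a(\sigma)t-T^{2/3+\varepsilon}).$$

(b) Let $\eta$ be a $(\lambda,\rho)$-fan, let $\sigma\in(\rho,\lambda)$, and put $\delta=6T^{-1/3+\varepsilon}/\gamma$. W.o.p.,
$$\xi_T^{\sigma-\delta}(x)\le\eta_T(x)\le\xi_T^{\sigma+\delta}(x)\quad\text{whenever }|x-a(\sigma)T|\le10T^{2/3+\varepsilon}.$$

(c) In the setting of (b), $E\big(h_T^\eta(a(\sigma)T)-\gamma\sigma^2T\big)^2\le CT^{2/3+\varepsilon}$ for $T\ge1$.

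These estimates are uniform for $\sigma$ in compact subsets of the stated intervals.

The exponent $8/9$ in Theorem 1 is presumably not optimal; one expects $2/3$. We do not identify limit laws for the fluctuations.

### Method

With long jumps, the basic coupling does not preserve the order of height functions. We replace ordering by *shields*. A shield is a block of extra particles, evolved in a separate copy of the system. A perturbation can overtake a shield only by absorbing nearly all of it.

A random block of $\sqrt b$ particles in $b$ sites changes the equilibrium law by a density bounded in $L^2$. Most of its particles therefore follow the characteristic. A cascade of ever smaller blocks turns "most" into "all", with moderate probability. Concentration of measure then lets us restart after each failure, which makes the probability overwhelming.

## 2. Tools

Constants may depend on $p$, on $\varepsilon$, and on a compact set $K\subset(0,1)$ containing the densities. A polynomial number of events that hold uniformly w.o.p. hold simultaneously w.o.p. Initial configurations may be random, but are independent of the subsequent clocks.

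### Standard facts

**(F1) Finite speed.** A *ring path* is a path that may move between the endpoints of a ring when it occurs. Discrepancies follow ring paths. The expected number of ring paths from a given site with $n$ jumps by time $t$ is $(2t)^n/n!$. So the probability that one travels a distance $r\ge C_0t$ by time $t$ is at most $e^{-cr}$.

**(F2) Hoeffding's inequality.** Fix a time, a density, and a local function with translates $\phi_x$. W.o.p., every interval $I\subset[-T^2,T^2]$ satisfies
$$\Big|\sum_{x\in I}\big(\phi_x(\xi_t^\rho)-E\phi_0(\xi_0^\rho)\big)\Big|\le|I|^{1/2}\log T.$$

**(F3) Current identities** [BS2, Section 2, which allows bounded jumps]. For integer $y$,
$$Eh_t^{\xi^\rho}(y)=tF(\rho)-\rho y,\qquad \operatorname{Var}h_t^{\xi^\rho}(y)=\rho(1-\rho)E_\rho|X(t)-y|.$$

**(F4) The Quastel–Valkó bound** [QV2]. Uniformly in $\rho\in K$ and $t\ge1$,
$$E_\rho(X(t)-a(\rho)t)^2\le Ct^{4/3}.$$

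Uniformity in $\rho$ comes from their proof, as follows. Let $N(\mu)$ be the squared resolvent norm, at parameter $\mu$, of the normalized current defined in [QV1].

- For TASEP, (F4) holds with a constant continuous in $\rho$ [BS2, Theorem 1.1]. The Green–Kubo formula then gives $N(\mu)\le C\mu^{-1/3}$ for $\mu\le1$, uniformly on $K$.
- The two comparison propositions of [QV1, Section 2] transfer this bound to $p$, with constants depending only on $p$.
- Finally, [QV2] gives $\mathcal D(t)\le\sum z^2p(z)+12\rho(1-\rho)N(1/t)$.

### Opposite discrepancies rarely cross

For a pair $(\eta,\zeta)$, call a site a *plus* if $\eta>\zeta$ there and a *minus* if $\eta<\zeta$. The next lemma is a variant of the annihilation arguments of Liggett [L] and Bramson and Mountford [BM].

**Lemma 1.** Suppose $\eta_0\ge\zeta_0$ on $(-\infty,z]$ and $\eta_0\le\zeta_0$ on $(z,\infty)$. The following holds w.o.p., uniformly in $\eta_0,\zeta_0,z$. At no time $t\le T$ does a plus have $\log^2T$ or more minuses on its left, or a minus have $\log^2T$ or more pluses on its right.

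*Proof.* By symmetry it suffices to prove the first assertion for every $p$. Exchanging particles with holes reverses all rings, and exchanging $\eta$ with $\zeta$ restores the signs. So we may assume that $p$ charges a positive integer. Then every integer $n\ge n_0$ is a sum of elements of the support of $p$, for some $n_0\ge1$.

Each site is in one of the states $00,+,-,11$. A ring between a plus and a minus annihilates both. Label the discrepancies, and exchange the labels whenever a ring joins two of the same sign. Tag one plus.

Suppose the tag is at $x$ and there is a minus at $y\in x+[n_0,n_0+R]$. We claim that a sequence of at most $n_1=n_1(p)$ rings, at bounded distance from $x$, annihilates the tag. Take a shortest path from $x$ to $y$ with steps in the support of $p$, and stop it at its first minus. Rings along the path sort its interior into $00$'s, then pluses, then $11$'s. Further rings move the tag forward through the $00$'s and pluses, and move the minus backward through the $11$'s. One more ring annihilates them.

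Whenever such a minus is present and no attempt is in progress, start an *attempt*. It consists of the next $n_1$ rings touching $[x-r,x+r]$. Here the constant $r>n_0+(n_1+1)R$ is large enough for this interval to contain the path. Given the past, each attempt annihilates the tag with probability at least $c>0$. During one attempt, at most $2r+1+n_1$ labels are ever at distance in $[n_0,n_0+R]$ to the right of the tag.

Suppose the tag survives and has $n$ minuses on its left. At least $n-n_0$ of these started at distance at least $n_0$ to its right. Each of them passed through that range of distances, because one ring changes the distance by at most $R$. So at least $(n-n_0)/(2r+1+n_1)-1$ attempts failed. This has probability at most $Ce^{-cn}$.

Take a union bound over tags starting within $T^2$ of $z$, and use (F1) for the others. ∎

If $A$ is a set of holes of $\omega_0$, let $A_t$ be the set of discrepancies between the processes started from $\omega_0\cup A$ and $\omega_0$. We say that $A$ is *evolved over* $\omega$. Different sets are always evolved separately, with the same clocks.

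If $D$ lies to the left of a finite set $A$, then Lemma 1 for the pair $(\omega\cup D,\omega\cup A)$ gives the **shield principle**: w.o.p.,
$$|A_T\setminus D_T|\ge\log^2T\quad\Longrightarrow\quad\sup D_T\le\max A_T.\tag{2}$$

### Random blocks

**Lemma 2.** Let $\omega_0=\{x:u_x\le r_x\}$, and let $A=\{x\in I:r_x<u_x\le r_x+\delta\}$, where $0\le r_x\le1-\delta$. Suppose that $\sum_x(r_x-\rho)^2\le\kappa$ and $\delta^2|I|\le\kappa$. Evolve $A$ over $\omega$. Then the expected number of points of $A_t$ at distance more than $b$ from $I+a(\rho)t$ is at most
$$C(\kappa)\,\delta|I|\,P_\rho\big(|X(t)-a(\rho)t|>b\big)^{1/2}.$$

*Proof.* Add the points $x\in A$ in increasing order of $u_x-r_x$. Each addition creates one second-class particle, and these particles make up $A_t$. Given $u_x-r_x=\theta\le\delta$, the particle added at $x$ sees a product measure with densities $r'_y=r_y+\theta\mathbf 1_I(y)$. Its density with respect to the Bernoulli($\rho$) product measure has second moment
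$$\prod_{y\ne x}\Big(1+\frac{(r'_y-\rho)^2}{\rho(1-\rho)}\Big)\le e^{4\kappa/(\rho(1-\rho))}.$$
Apply Cauchy–Schwarz, integrate over $\theta$, and sum over $x$. ∎

## 3. The lower bounds in Theorem 2

By (F3) and Jensen's inequality, it suffices to show that $E_\rho|X(t)-at|\ge ct^{2/3}$ for large $t$. By reflection we may assume $\gamma>0$. Suppose instead that
$$E_\rho|X(t)-at|=o(t^{2/3})\tag{3}$$
along a sequence $t\to\infty$. As in [CG, BS1], we perturb the density by order $t^{-1/3}$.

Put $b=t^{2/3}$, $\delta=\kappa t^{-1/3}$ and $\lambda=\rho+\delta$. Write $h^\eta=h_t^\eta(at)$ and $m=Eh^{\xi^\rho}$. By (F3) and (F4),
$$Eh^{\xi^\lambda}=m-\gamma\kappa^2t^{1/3}+o(1),\qquad \operatorname{Var}h^{\xi^\lambda}\le C(1+\kappa)t^{2/3}.$$
Fix $\kappa$ so large that $P(h^{\xi^\lambda}\le m-2t^{1/3})\ge0.9$ for large $t$.

Let $\omega_0$ equal $\xi_0^\lambda$ on $(0,5b]$ and $\xi_0^\rho$ elsewhere. Evolve over $\omega$ the sets
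$$D=(\xi_0^\lambda\setminus\xi_0^\rho)\cap(5b,\infty),\qquad A=\{x\in(2b,3b]:\lambda<u_x\le\lambda+100\delta\}.$$
The configuration $\omega_0\cup D$ is obtained from $\xi^\lambda_0$ by deleting particles at nonpositive sites. So (1) gives
$$h^\omega=h^{\omega\cup D}+|D_t\cap(-\infty,at]|\le h^{\xi^\lambda}+|D_t\cap(-\infty,at]|.\tag{4}$$

Let $W=at+[b,4b]$. By Lemma 2 and (3), $|A_t\setminus W|=o(t^{1/3})$ in probability. Also $|A|=(100+o(1))\delta b$ in probability. Since $D_t\subset\xi_t^\lambda\setminus\xi_t^\rho$, Markov's inequality gives $|D_t\cap W|\le40\delta b$ with probability at least $0.9$.

So, with probability at least $0.9-o(1)$, the window $W$ contains at least $50\delta b$ points of $A_t\setminus D_t$. Lemma 1 for the pair $(\omega\cup A,\omega\cup D)$ then shows that no point of $D_t\setminus A_t$ lies to the left of $W$. In that case the last term in (4) is at most $|A_t\setminus W|$. Hence
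$$P(h^\omega\le m-t^{1/3})\ge0.7$$
for large $t$ in the sequence.

On the other hand, the law of $\omega_0$ has an $L^2$-bounded density with respect to that of $\xi_0^\rho$. So this probability is at most $C(\kappa)P(h^{\xi^\rho}\le m-t^{1/3})^{1/2}$. That tends to $0$ by (3), (F3) and Chebyshev's inequality, a contradiction. ∎

## 4. Finite perturbations follow the characteristic

In this section $\xi=\xi^\rho$, $a=a(\rho)$, and $\gamma$ may have either sign. A *$k$-perturbation* of $\omega_0$ is a configuration that differs from it at no more than $k$ sites, all nonpositive. Define
$$f_{k,\Lambda,T}(\omega_0)=\sup_{\zeta_0}P\big(\zeta_t(x)\ne\omega_t(x)\text{ for some }t\le T,\ x>at+\Lambda\big),$$
where the supremum is over $k$-perturbations of $\omega_0$. Consider the following statement.

> $\mathbf P(\alpha)$: for every jump law and every $K$, the quantity $Ef_{T^{1/3+3\alpha},\,T^{2/3+4\alpha},\,T}(\xi_0)$ is negligible, uniformly in $\rho\in K$.

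By reflection, $\mathbf P(\alpha)$ also controls motion to the left.

**Proposition 3.** $\mathbf P(\alpha)$ holds for arbitrarily small $\alpha>0$.

Applied to a single discrepancy, this gives the tail bound in Theorem 2. The moment asymptotics then follow from (F1) and Section 3.

$\mathbf P(1/10)$ holds by (F1). We assume $\mathbf P(\alpha)$ with $\alpha\le1/10$ and deduce $\mathbf P(\alpha')$ for
$$\alpha'=\frac{29\,\alpha}{30(1+\alpha/4)}.$$
Iterating proves the proposition. For large $L$ put
$$k=L^{1/3+3\alpha},\quad \ell=L^{2/3+4\alpha},\quad M=\lceil L^{\alpha/4}\rceil,\quad b=\ell/M,\quad T=L^{1+\alpha/4}.$$

### One time step

**Lemma 4.** There is an event $B$, determined by $\xi_0$, the clocks in $[0,L]$ and independent auxiliary randomness, with the following properties.

1. $P(B)\le L^{-\alpha/2}$ for large $L$.
2. Let $\zeta_0$ be any $k$-perturbation of $\xi_0$. W.o.p., either $B$ occurs or $\zeta_L=\xi_L$ on $(aL+b,\infty)$.
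3. Let $W=[aL-6\ell,aL+6\ell]$. The $L^1$ distance between $P(B\mid\xi_L)$ and $P(B\mid\xi_L|_W)$ is negligible.

*Proof.* **A cascade of shields.** Put $b_0=\lceil L^{2/3+\alpha}\rceil$ and $k_j=2^{-j}\sqrt{b_0}$. Let $d$ be the largest index with $k_d\ge\log^3L$.

A *cascade at $x$* consists of blocks $A^0,\dots,A^d$, each evolved over $\xi$. The block $A^j$ contains each hole of $\xi_0$ in $x+(4jb_0,(4j+1)b_0]$ independently with probability $k_j/((1-\rho)b_0)$. It is therefore a block as in Lemma 2, with $\delta=k_j/b_0$ and $\kappa=1$. Its *territory* is
$$Q_j=x+aL+((4j-1)b_0,(4j+2)b_0].$$
Call the cascade *good* if $A_L^d\subset Q_d$ and, for all $j$,
$$0.9k_j\le|A^j|\le1.1k_j,\qquad |A_L^j\setminus Q_j|\le0.1k_j.$$
By Lemma 2 and (F4), $E|A_L^j\setminus Q_j|\le Ck_jL^{-\alpha}$. The size conditions hold w.o.p. So a cascade is bad with probability at most $CL^{-\alpha}\log^3L$.

The territories are disjoint, so a good cascade satisfies
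$$|A_L^{j+1}\setminus A_L^j|\ge0.8k_{j+1}-0.1k_j=0.6k_{j+1}.$$
By (2), w.o.p. every good cascade satisfies
$$\max A_L^0\le\max A_L^1\le\dots\le\max A_L^d\le\sup Q_d.\tag{5}$$

**Many cascades.** Place $N=\lceil4k/k_0\rceil$ cascades at the points $i(4d+4)b_0$, $1\le i\le N$. Their total width is $O(L^{2/3+7\alpha/2}\log L)=o(b)$. Let $B^+$ be the event that more than half of them are bad. Markov's inequality gives $P(B^+)\le CL^{-\alpha}\log^3L$.

Evolve $D=\zeta_0\setminus\xi_0$ over $\xi$. It has at most $k$ points. Outside $B^+$, some good cascade therefore has $|D_L\cap Q_0|\le2k/N\le k_0/2$. For that cascade $|A^0_L\setminus D_L|\ge0.3k_0$. By (2) and (5), w.o.p. $\sup D_L\le aL+b$. Since $\zeta_L\subset\xi_L\cup D_L$, we obtain $\zeta_L\le\xi_L$ beyond $aL+b$.

The holes $1-\xi$ form an exclusion process with jump law $p^*(z)=p(-z)$ and the same characteristic speed. The same construction for them gives an event $B^-$ and the reverse inequality.

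Let $B$ be the event that $B^+\cup B^-$ occurs and that all blocks stay in $\{|x-at|\le3\ell\}$ during $[0,L]$. The latter condition holds w.o.p. by $\mathbf P(\alpha)$. This proves properties 1 and 2.

**Locality.** The event $B$ is determined by the auxiliary randomness, together with the values of $\xi$ and the rings in the strip $S=\{|x-at|\le4\ell,\ 0\le t\le L\}$.

Condition on the whole trajectory of $\xi$. The rings that move a particle can be read from the trajectory. The remaining rings form a Poisson process of intensity
$$p(y-x)\,\mathbf 1\{(\xi_t(x),\xi_t(y))\ne(1,0)\}\,dt.$$
To see this, use one family of clocks to drive $\xi$, and an independent family to supply the ineffective rings. Hence the conditional probability of $B$ is a function $\Phi\in[0,1]$ of the trajectory inside $S$.

The reversed process $(\xi_{L-s})$ is the stationary exclusion process with jump law $p^*$, whose characteristic speed is $-a$. Thus $g(\omega)=P(B\mid\xi_L=\omega)$ is the expectation of $\Phi$ for that process started from $\omega$.

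Let $\omega^x$ be $\omega$ flipped at $x$. Then $|g(\omega^x)-g(\omega)|$ is at most the probability that the resulting discrepancy enters the reversed strip. Average over $\omega$ and sum over $x\notin W$. The result is negligible, by $\mathbf P(\alpha)$ for $|x|\le L^2$ and by (F1) for $|x|>L^2$. The Efron–Stein inequality
$$E\big(g-E[g\mid\omega|_W]\big)^2\le\sum_{x\notin W}E\big(g(\omega^x)-g(\omega)\big)^2$$
now gives property 3. ∎

### Restarting after a failure

Let $H=\lceil\sqrt\ell\log L\rceil$, so that $H=o(k)$. Put
$$q_n=Ef_{k-nH,\,11n\ell,\,T}(\xi_0).$$
We claim that, for each fixed $n\ge0$,
$$q_{n+1}\le4ML^{-\alpha/2}q_n+\text{negligible}.\tag{6}$$

Let $\zeta_0$ be a $(k-(n+1)H)$-perturbation, chosen as a function of $\xi_0$. The number of discrepancies never increases. Let $at+Y(t)$ be the position of the rightmost one, with $Y(t)=-\infty$ if there is none.

For $1\le j\le M$, let $B_j$ be the event of Lemma 4 translated to time $(j-1)L$ and site $\lfloor(j-1)(aL+b)\rfloor$, with fresh auxiliary randomness. Apply $\mathbf P(\alpha)$ and Lemma 4 at these deterministic points. W.o.p., for every $j$ with $Y((j-1)L)\le(j-1)b$:

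- $Y(t)\le(j-1)b+\ell\le2\ell$ throughout $[(j-1)L,jL]$;
- either $B_j$ occurs or $Y(jL)\le jb$.

Suppose $Y$ exceeds $11(n+1)\ell$ by time $T\le ML$. Outside a negligible event, there is then a first $j\le M$ with $Y(jL)>jb$. For this $j$ the event $B_j$ occurs, $Y(jL)\le2\ell$, and the level $11(n+1)\ell$ is exceeded after time $jL$.

Let $\omega$ be $\xi_{jL}$ viewed from the site $\lceil ajL+10\ell\rceil$. Put
$$f=f_{k-(n+1)H,\,11n\ell,\,T},\qquad f'=f_{k-nH,\,11n\ell,\,T}.$$
By the Markov property, this value of $j$ contributes probability at most $E[\mathbf 1_{B_j}f(\omega)]$.

In the new coordinates, the window $W$ attached to $B_j$ lies in $(-\infty,0]$. Suppose $\omega'$ differs from $\omega$ at no more than $H$ sites, all in $W$. Then
$$f(\omega)\le2f'(\omega').\tag{7}$$
Indeed, $\omega$ and each of its admissible perturbations are $(k-nH)$-perturbations of $\omega'$. Wherever they differ from each other, one of them differs from $\omega'$.

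Condition on the coordinates outside $W$, and let $\bar f$ be the conditional mean of $f'$. The set $\{f'\le2\bar f\}$ has conditional probability at least $1/2$. For any product measure on $\{0,1\}^W$, the points at Hamming distance more than $H$ from such a set have probability at most $2e^{-H^2/|W|}$ [T, Proposition 2.1.1]. This is negligible. So (7) gives $f(\omega)\le4\bar f$ w.o.p.

Since $\bar f$ is independent of $\omega|_W$, property 3 of Lemma 4 yields
$$E[\mathbf 1_{B_j}f(\omega)]\le4P(B_j)\,q_n+\text{negligible}.$$
Summing over $j$ proves (6).

It follows that $q_n=O(L^{-n\alpha/4})$ for every fixed $n$. Finally,
$$T^{1/3+3\alpha'}=kL^{-\alpha/60},\qquad T^{2/3+4\alpha'}=\ell L^{\alpha/30}.$$
So for each $n$, the quantity in $\mathbf P(\alpha')$ is at most $q_n$ once $L$ is large. This proves Proposition 3 and completes Theorem 2. ∎

## 5. Proof of Theorem 3

From now on $\gamma>0$, so $a(\cdot)$ is decreasing. We begin with a macroscopic estimate.

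**Lemma 5.** Fix $0<\sigma^*<\sigma'<1$. W.o.p., $\xi_T^{\sigma^*,+}\le\xi_T^{\sigma'}$ on $(a(\sigma^*)T,\infty)$.

*Proof.* Put $\zeta=\xi^{\sigma^*,+}$, $v=a(\sigma')$, $\Delta=\sigma'-\sigma^*$ and $w=\sqrt T$. Define
$$\phi_x(\eta)=\sum_zzp(z)\eta(x)(1-\eta(x+z))-v\eta(x).$$
Its mean at density $\sigma$ is $G-\gamma(\sigma-\sigma')^2$, where $G=\gamma\sigma'^2$.

For any process $\eta$, Dynkin's formula for $w^{-1}\int_0^wh^\eta_t(vt+r)\,dr$ gives
$$h_T^\eta(vT)=\int_0^T\frac1w\sum_{vt<x\le vt+w}\phi_x(\eta_t)\,dt+\mathcal M_T+O(w+T/w).\tag{8}$$
The martingale $\mathcal M$ has jumps of size $O(1/w)$ at total rate $O(w)$. By the exponential martingale inequality, $|\mathcal M_T|\le T^{3/4}$ w.o.p.

Fix $m$ and put $\sigma_i=\sigma^*+i(1-\sigma^*)/m$ for $0\le i\le m$. At a fixed time $t\le T$, let $y_i$ be the rightmost plus of the pair $(\zeta,\xi^{\sigma_i})$. Then $y_0\ge\dots\ge y_m=-\infty$, and $\zeta_t=\xi_t^{\sigma^*}$ beyond $y_0$. By Lemma 1, w.o.p.
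$$\xi_t^{\sigma_i}\le\zeta_t\le\xi_t^{\sigma_{i+1}}\quad\text{on }(y_{i+1},y_i],$$
apart from at most $\log^2T$ sites.

Apply (F2) on each of these $m+1$ pieces. W.o.p., the integrand in (8) is at most $G+C/m$ for $\zeta$. For $\xi^{\sigma^*}$ it equals $G-\gamma\Delta^2+o(1)$. By Fubini's theorem and Markov's inequality, w.o.p. both statements hold outside a set of times of measure at most $1$. Taking $m$ large and using (1), we get w.o.p.
$$|(\zeta_T\setminus\xi_T^{\sigma^*})\cap(vT,\infty)|=h_T^\zeta(vT)-h_T^{\xi^{\sigma^*}}(vT)\le\tfrac32\gamma\Delta^2T.$$

By (F2), the interval $(vT,a(\sigma^*)T]$ contains $(2\gamma\Delta^2+o(1))T$ points of $\xi_T^{\sigma'}\setminus\xi_T^{\sigma^*}$. So it contains at least $cT$ minuses of the pair $(\zeta,\xi^{\sigma'})$. By Lemma 1, there is no plus to its right. ∎

### Part (a)

Let $\mathbf Q(\theta)$ be the following statement: w.o.p., uniformly for $\sigma$ in compact sets,
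$$\xi_T^{\sigma,+}=\xi_T^\sigma\quad\text{on }(a(\sigma)T+T^\theta,\infty).$$
It holds for $\theta>1$ by (F1). Let $\theta_*$ be the infimum of the exponents for which it holds, and suppose that $\theta_*>2/3$.

Take $\theta$ slightly above $\theta_*$, and a small $\alpha$ for which $\mathbf P(\alpha)$ holds. Put
$$L=T^{3/(3\theta_*+1)},\qquad k=\lfloor L^{1/3+3\alpha}\rfloor,\qquad \ell=L^{2/3+4\alpha},\qquad n=\lceil\sqrt\ell\,\rceil.$$
Choose $s_0\in[L^{1+7\alpha},L^{1+7\alpha}+L]$ so that $T-s_0$ is a multiple of $L$. For small $\alpha$ we have $s_0<T$. Note that $n\ell=o(s_0)$. Put $s_m=s_0+mL$.

Fix $\max K<\sigma^*<\sigma'<1$. For $\sigma\in K$, put $\zeta=\xi^{\sigma,+}$ and $\sigma_i=\sigma+i(\sigma'-\sigma)/n$. Define the barriers
$$\beta_{i,m}=a(\sigma)s_m+s_0^\theta+4\ell(m-i).$$
We claim that w.o.p., for all $0\le i\le n$ and all $m$ with $s_m\le T$,
$$\zeta_{s_m}\le\xi_{s_m}^{\sigma_i}\quad\text{on }(\beta_{i,m},\infty).\tag{9}$$

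For $m=0$, use $\zeta\le\xi^{\sigma_i,+}$ and $\mathbf Q(\theta)$. This suffices because $(a(\sigma)-a(\sigma_i))s_0\ge cis_0/n\ge4\ell i$.

Assume (9) for $m$. Let $\omega^i$ be the process started at time $s_m$ from $\zeta_{s_m}\cup\xi_{s_m}^{\sigma_i}$. Then $\zeta\le\omega^i\le\omega^{i+1}$ and $\omega^i\ge\xi^{\sigma_i}$. We show by downward induction on $i$ that
$$\omega^i_{s_{m+1}}=\xi^{\sigma_i}_{s_{m+1}}\quad\text{on }(\beta_{i,m+1},\infty).\tag{10}$$

For $i=n$, Lemma 5 and (F1) place all discrepancies to the left of $a(\sigma^*)s_m+CL$. This is less than $\beta_{n,m+1}$, because $a(\sigma)-a(\sigma^*)\ge c$ and $L+n\ell=o(s_0)$.

For $i<n$, put $z=\beta_{i,m+1}-2\ell-a(\sigma_i)L$. Since $a(\sigma_i)\le a(\sigma)$, we have $z\ge\beta_{i,m}$. Let $A$ consist of the first $k$ holes of $\xi_{s_m}^{\sigma_i}$ to the right of $z$. By (9), the set $D=\omega^i_{s_m}\setminus\xi_{s_m}^{\sigma_i}$ lies to the left of $A$. Evolve both sets over $\xi^{\sigma_i}$ for time $L$.

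W.o.p. $A\subset(z,z+Ck]$. Then $\mathbf P(\alpha)$ places $A_L$ inside $I=(\beta_{i+1,m+1},\beta_{i,m+1}]$. On $I$, (10) for $i+1$ gives $D_L\subset\xi_{s_{m+1}}^{\sigma_{i+1}}\setminus\xi_{s_{m+1}}^{\sigma_i}$. By (F2),
$$|D_L\cap I|\le C\sqrt\ell\log T=o(k).$$
The shield principle (2) now gives $\sup D_L\le\max A_L\le\beta_{i,m+1}$. This proves (10), and hence (9). Only polynomially many negligible events were discarded.

Take $i=0$ in (9). At time $T$, the discrepancies extend beyond $a(\sigma)T$ by at most $s_0^\theta+4\ell T/L$. As $\alpha\downarrow0$ and $\theta\downarrow\theta_*$, the exponents of $T$ in both terms tend to
$$\frac{3\theta_*}{3\theta_*+1}<\theta_*.$$
This contradicts the definition of $\theta_*$. So $\mathbf Q(\theta)$ holds for every $\theta>2/3$.

Apply this at all integer times in $[\sqrt T,T]$, and use (F1) at the other times. This gives the first half of (a). The map $\eta(x)\mapsto1-\eta(-x)$ preserves the dynamics and gives the second half. ∎

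### Part (b)

For $\sigma\in(\rho,\lambda)$ we have $\xi^{\sigma,-}\le\eta\le\xi^{\sigma,+}$. By (a), w.o.p.
$$\eta_T\le\xi_T^\sigma\ \text{ on }(a(\sigma)T+T^{2/3+\varepsilon},\infty),\qquad \eta_T\ge\xi_T^\sigma\ \text{ on }(-\infty,a(\sigma)T-T^{2/3+\varepsilon}).\tag{11}$$
Applying (11) at $\sigma\pm\delta$ gives (b). We also record that, by (F2), w.o.p.
$$\big|\{x\in\xi_T^{\sigma+\delta}\setminus\xi_T^{\sigma-\delta}:|x-a(\sigma)T|\le10T^{2/3+\varepsilon}\}\big|\le CT^{1/3+2\varepsilon}.\tag{12}$$

### Part (c)

Write $a=a(\sigma)$. We compare the currents of $\eta$ and $\xi^\sigma$ across the line $x=at$ during a time interval $[s,2s]$.

At time $s$, replace $\eta_s$ by $\xi_s^\sigma$ on the window $|x-as|\le4s^{2/3+\varepsilon}$. By (b) and (12), w.o.p. this changes at most $Cs^{1/3+2\varepsilon}$ sites. By (1), it changes the subsequent current by at most that amount.

By (11), the modified configuration lies between two others. The lower one is $\xi_s^\sigma$ emptied to the right of the window. The upper one is $\xi_s^\sigma$ filled to the left of the window. By (a), w.o.p. both evolutions agree with $\xi^\sigma$ within distance $R+1$ of the line throughout $[s,2s]$. So the modified process has exactly the same current across the line as $\xi^\sigma$.

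Sum over dyadic intervals from $T$ down to a time of order $T^{1/3}$. Before that time both currents are $O(T^{1/3})$ w.o.p., by counting rings near the line. Hence w.o.p.
$$|h_T^\eta(aT)-h_T^{\xi^\sigma}(aT)|\le CT^{1/3+2\varepsilon}.$$
Both currents have fourth moment $O(T^4)$, so the exceptional event contributes negligibly in $L^2$. By (F3) and (F4), the stationary current has mean $\gamma\sigma^2T+O(1)$ and variance $O(T^{2/3})$. Since $\varepsilon$ is arbitrary, (c) follows. ∎

## 6. Proof of Theorem 1

So far we have controlled only the edge of a perturbation. The particle $X$ lies inside a cloud of discrepancies and can be handed from one to the next. We control this with a pathwise argument.

Let $\xi=\xi^\sigma$ and $a=a(\sigma)$. For a hole $x$ of $\xi_s$, let $X^{x,s}$ be the second-class particle added to $\xi$ at that point. W.o.p., for all $0\le s\le t\le T$ and all holes with $|x|\le T^2$,
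$$|X^{x,s}(t)-x-a(t-s)|\le T^\varepsilon\big(1+(t-s)^{2/3}\big).\tag{13}$$
For integers $s,t$ with $t-s\ge T^{\varepsilon/2}$, this follows from Proposition 3 and a union bound. Shorter intervals and fractional parts are covered by (F1).

**Lemma 6.** Suppose (13) holds. Let $\xi\le\eta\le\eta'$ be processes on $[s,t]\subset[0,T]$ with $\eta'\setminus\eta=\{X\}$. Suppose that $D=\eta'\setminus\xi$ has $k$ points, which stay in $[-T^2,T^2]$. Then
$$|X(t)-X(s)-a(t-s)|\le CT^\varepsilon\big(k+k^{1/3}(t-s)^{2/3}\big).$$

*Proof.* Let $Z_1<\dots<Z_k$ be the points of $D$, and put $Z_0=-\infty$. One ring changes each $Z_i$ by at most $R$. Call $i$ *detached* when $Z_i-Z_{i-1}>R$.

Suppose $i$ is detached throughout $[r',r)$. Then no ring in $(r',r]$ touches both groups $\{Z_1,\dots,Z_{i-1}\}$ and $\{Z_i,\dots,Z_k\}$, and no point jumps over the other group. So a ring path that is contained in $D$ stays in its group. This applies to $X$. By monotonicity it also applies to $X^{Z_i(r'),r'}$. Therefore
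$$Z_i(r)\le X^{Z_i(r'),r'}(r),\qquad\text{and}\qquad X(r)\ge Z_i(r)\ \Rightarrow\ X(r')\ge Z_i(r').\tag{14}$$

We now go backward in time through pairs $(i,r)$ with $X(r)\ge Z_i(r)$. Start with $r=t$ and the index $i$ for which $Z_i(t)=X(t)$. Given $(i,r)$, let $r'\in[s,r]$ be the smallest time such that $i$ is detached throughout $[r',r)$. If $r'=s$, stop.

Otherwise $i$ is not detached just before $r'$. Let $i'<i$ be the largest index that is detached just before $r'$. Then
$$Z_i(r')\le Z_{i'}(r')+3R(i-i'),$$
and we continue from $(i',r')$.

Index $1$ is always detached, so the procedure stops after at most $k$ steps. By (14), it ends at an index with $Z_i(s)\le X(s)$. The time intervals partition $[s,t]$; call their lengths $\tau_j$. Summing (13) and (14) gives
$$X(t)-X(s)-a(t-s)\le3Rk+T^\varepsilon\sum_j(1+\tau_j^{2/3}).$$
Hölder's inequality gives the upper bound in the lemma. The mirror-image argument gives the lower bound. ∎

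Now let $\eta\le\eta'$ be the two fans whose discrepancy is $X$, and put $V(t)=X(t)/t$.

**Step 1: the speed changes slowly.** Fix a compact interval $J\subset(a(\lambda),a(\rho))$. Let $s$ be a large integer and $L=\lceil s^{2/3}\rceil$. For each site $x$ with $x/s\in J$, define $\sigma$ by $a(\sigma)=x/s$.

The following hold w.o.p., simultaneously for all these $x$:

- Theorem 3(b) and (12) at time $s$, for both $\eta$ and $\eta'$;
- estimate (13) for $\xi^{\sigma-\delta}$, with $T=2s$.

Suppose $X(s)=x$. Outside the window $|y-x|\le10s^{2/3+\varepsilon}$, replace both $\eta_s$ and $\eta'_s$ by $\xi_s^{\sigma-\delta}$. By (F1), w.o.p. this does not change $X$ during $[s,s+L]$. Lemma 6 now applies with $k\le Cs^{1/3+2\varepsilon}$. Since $\delta L=O(s^{1/3+\varepsilon})$, we get
$$|X(t)-x-a(\sigma)(t-s)|\le Cs^{5/9+2\varepsilon}\qquad(s\le t\le s+L).$$
Thus w.o.p.
$$V(s)\in J\quad\Longrightarrow\quad\sup_{s\le t\le s+L}|V(t)-V(s)|\le Cs^{-4/9+2\varepsilon}.\tag{15}$$

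**Step 2: convergence in law.** We use the identity of [FK]. Let $\hat\eta$ be the fan with density $\lambda$ at the origin. Changing that density to $\rho$ translates its law by one site. Therefore
$$(\lambda-\rho)P(X(t)=x)=E\hat\eta_t(x)-E\hat\eta_t(x+1).$$
Summing gives $(\lambda-\rho)P(X(t)\ge y)=E\hat\eta_t(y)-\rho$. By Theorem 3(b), the right side tends to $\sigma-\rho$ when $y=\lceil a(\sigma)t\rceil$ and $\sigma\in(\rho,\lambda)$. So $V(t)$ converges in law to the uniform distribution on $[a(\lambda),a(\rho)]$.

**Step 3: summation.** As in [MG, ACG], we sum the errors along a sequence of times. Let $s_1=1$ and $s_{n+1}=s_n+\lceil s_n^{2/3}\rceil$, so that $s_n\asymp n^3$. By Borel–Cantelli, almost surely (15) holds at $s=s_n$ for all large $n$. For $\varepsilon<1/18$,
$$\sum_{m\ge n}s_m^{-4/9+2\varepsilon}=O\big(s_n^{-1/9+2\varepsilon}\big).$$

Let $J'$ be a compact interval in the interior of $J$. Suppose that $V(s_n)\in J'$ for infinitely many $n$. After a sufficiently late visit, the sum of all remaining errors is too small to take $V$ out of $J$. Hence $V(t)$ converges to a limit $U$, and
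$$V(t)-U=O(t^{-1/9+2\varepsilon}).$$

By Step 2, the probability of infinitely many visits to $J'$ is at least $|J'|/(a(\rho)-a(\lambda))$. Letting $J'$ and $J$ exhaust the fan shows that the conclusion holds almost surely. Step 2 identifies the law of $U$. Since $\varepsilon$ is arbitrary, Theorem 1 follows. ∎
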